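\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\boldsymbol{X}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Existence of Pathwise Theories for Wiener Functionals and Converses to the Universal Limit Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Rough path theory represents a Wiener functional as a continuous function of a polynomial lift of the noise. We prove that a representation of this kind exists in a given degree if and only if the functional satisfies a corresponding invariance principle. As an application we show that It\^o calculus cannot be recovered from any polynomial lift, whatever its degree and norm. For a generic $C^1$ function $f$, the integral $\int f(B^1)\,dB^2$ is nowhere continuous as a function of any such lift, and Brownian local time admits no representation either. We also prove a converse to the sewing lemma, and show that for fractional Brownian motion no polynomial lift lowers the regularity exponents in Lyons' universal limit theorem.
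\end{abstract}

\section{Introduction}

Lyons' theory of rough paths \cite{Lyons} solves a stochastic differential equation in two steps. The noise is lifted to a richer object by probabilistic means, and the solution is then obtained from the lift by a continuous map. The first step was carried out by Coutin and Qian \cite{CQ} for fractional Brownian motion with Hurst parameter $H>1/4$, and by Friz and Victoir \cite{FV} for large classes of Gaussian processes. Since the second step is continuous, limit theorems need only be proved for the lift. In this way Ledoux, Qian and Zhang \cite{LQZ} obtained large deviations and the support theorem, and Boedihardjo, Geng and Qian \cite{BGQ} obtained quasi-sure convergence and large deviations for capacities. Regularity structures \cite{Hairer} follow the same plan. In the standard examples the lift is a Banach-valued \emph{polynomial} of the Gaussian noise, a point of view developed in \cite{HW} and \cite{ChiusoleFriz}.

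The method asks more of the coefficients than It\^o calculus does. For Brownian motion it uses two derivatives, where It\^o needs a Lipschitz condition. One may ask whether this is a defect of the particular lift. We could add further multilinear expressions in the noise, measure them in finer norms, and adapt both choices to the equation. The known negative results leave this possibility open. Lyons \cite{Lyons91} showed that no Banach space carrying Wiener measure makes the L\'evy area continuous (see also Sugita \cite{Sugita}), which concerns lifts of degree one. Davie \cite{Davie} showed that the regularity assumptions are essentially sharp for paths of finite $p$-variation, $p<3$. In his examples, however, the path and the vector field are fitted to each other, and he proved that a fixed It\^o equation with $C^{1+\varepsilon}$ coefficients is uniquely solvable along almost every Brownian path. Chevyrev and Ferrucci \cite{ChevyrevFerrucci} recently classified the local, square integrable rough path lifts of fractional Brownian motion. To our knowledge, no criterion is known for the existence of a suitable polynomial lift, and no It\^o equation has been shown to escape all of them.

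Let us fix the terminology; details can be found in \cite{FV}. A smooth path $x$ in $\R^d$ has iterated integrals
\[
x^i_{s,t}=\int_{s<t_1<\cdots<t_i<t}dx_{t_1}\otimes\cdots\otimes dx_{t_i},\qquad 1\leqslant i\leqslant[p].
\]
A \emph{geometric $p$-rough path} is a limit of such collections, the $i$-th level converging in $p/i$-variation. We write $C^\gamma$ for the usual space of bounded functions with $\gamma$ bounded derivatives, in the H\"older sense when $\gamma$ is not an integer. The \emph{universal limit theorem} \cite{Lyons} reads as follows.

\begin{thm}\label{ULT}
Let $\gamma>p$. For $V\in C^\gamma$, the solution of $dy=V(y)\,dx$ extends to a continuous function of the starting point and the geometric $p$-rough path. For $g\in C^{\gamma-1}$, the integral $\int g(x)\,dx$ extends continuously as well.
\end{thm}

\begin{rem}
For fractional Brownian motion any $p>1/H$ can be used. The theorem therefore covers vector fields with more than $1/H$ derivatives and integrands with more than $1/H-1$ derivatives.
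\end{rem}

The purpose of this article is to determine how far such theorems can go when the lift is arbitrary. We define the \emph{order} of a Wiener functional as the least degree of a polynomial lift that makes it continuous. Continuity is required only on a set of full measure, and only along sequences which converge coordinatewise with a uniform bound. This is a weak requirement, so that infinite order is a strong conclusion.

Our first aim is to characterize the order. Theorem \ref{characterization} says that a functional has order at most $k$ if and only if its law is stable under every approximation of the noise for which maxima of polynomials of degree $k$ are dominated by the Gaussian ones. Thus invariance principles, which are usually deduced from a pathwise theory, are in fact equivalent to the existence of one. The proof is an infinite dimensional form of the duality between limited independence and sandwiching polynomials, due to Bazzi \cite{Bazzi} and to Benjamini, Gurel-Gurevich and Peled \cite{BGP}. We then construct a large supply of dominated approximations. They are related in spirit to the weak Brownian motions of \cite{FWY} and the $k$-wise independent walks of \cite{BKR}.

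Our second aim is to prove converse theorems for Brownian motion. We show that an additive functional of order $k$ is approximated in total variation by polynomial germs of degree $k$ (Theorem \ref{converse sewing}). Local expansions, as in Gubinelli's approach \cite{Gubinelli}, are therefore unavoidable, and local time has infinite order. For an individual bounded H\"older function $f$ we prove the implications
\[
f\in B^1_{\infty,1}\ \Longrightarrow\ \int_0^1 f(B^1)\,dB^2\text{ has finite order}\ \Longrightarrow\ f\in B^1_{1,1,\mathrm{loc}}
\]
in terms of Besov spaces (Theorem \ref{converse regularity}). For generic $f\in C^1$, knowing any polynomial lift to any positive accuracy places no restriction on the value of the integral. In particular, there are uniformly elliptic equations with $C^1$ coefficients which no polynomial lift can treat.

Finally we show that both exponents in Theorem \ref{ULT} are optimal among all polynomial lifts of fractional Brownian motion, for every $H\in(1/4,1)$ (Theorem \ref{sharpness}).

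Some restriction on the lift is needed for these questions to make sense, since otherwise the functional could be included in it. Non-polynomial lifts, such as the averaged vector fields of \cite{CG}, are outside our scope.

\section{Pathwise Continuity and Invariance Principles}

Let $(W,\mathcal H,\PP)$ be an abstract Wiener space. A \emph{coordinate system} is an orthonormal basis $\xi_1,\xi_2,\dots$ of the first Wiener chaos. For $k\geqslant1$, let $\mathcal P_k$ be the sum of the chaoses of order $0,\dots,k$. For a separable Banach space $E$, let $\mathcal P_k(E)$ be the closure in $L^1(W;E)$ of the $E$-valued polynomials of degree at most $k$ in finitely many coordinates. This space does not depend on the coordinate system, and we call its elements \emph{polynomial lifts}. The identity of $W$ belongs to $\mathcal P_1(W)$, and a canonical Gaussian $p$-rough path is a polynomial lift of degree $[p]$. We write $\supp Z$ for the support of the law of $Z$.

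We use the equivalence of moments (see \cite[Section 3.2]{dlPG}): for a constant depending only on $k$,
\begin{equation}\label{moments}
\big(\E\|Z\|^2\big)^{1/2}\leqslant C_k\,\E\|Z\|,\qquad Z\in\mathcal P_k(E).
\end{equation}
In particular $\mathcal P_k(\R)=\mathcal P_k$.

\begin{defn}
An \emph{enhancement of degree $k$} is a sequence $\X=(Q_j)_{j\geqslant1}$ of Borel versions of elements of $\mathcal P_k$ such that $\|\X\|=\sup_j|Q_j|$ is integrable. A Borel map $F$ from $W$ to a Polish space has \emph{order at most $k$} if there are such an $\X$ and a set $W_0$ of full measure with the following property. Whenever $w_n,w\in W_0$ satisfy
\begin{equation}\label{convergence}
Q_j(w_n)\to Q_j(w)\ \text{ for every }j,\qquad\sup_n\|\X(w_n)\|<\infty,
\end{equation}
we have $F(w_n)\to F(w)$. If there is no such $k$, then $F$ has \emph{infinite order}.
\end{defn}

Lemma \ref{basic} below shows that this covers every continuous function of a polynomial lift.

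\begin{defn}
A probability measure $\nu\ll\PP$ is \emph{$(k,C)$-dominated} if
\[
\E_\nu\max_{j\leqslant n}|Q_j|\leqslant C\,\E\max_{j\leqslant n}|Q_j|
\]
for all $n$ and all $Q_1,\dots,Q_n\in\mathcal P_k$. A \emph{$k$-approximation} is a sequence of $(k,C)$-dominated measures, with a common $C$, which converges weakly to $\PP$.
\end{defn}

The main result of this section is the following.

\begin{thm}\label{characterization}
A Borel map $F$ from $W$ to a Polish space has order at most $k$ if and only if, for every $k$-approximation $(\nu_m)$, the law of $F$ under $\nu_m$ converges weakly to its law under $\PP$.
\end{thm}

We begin with some elementary facts.

\begin{lem}\label{basic}
Let $Z\in\mathcal P_k(E)$.

(1) If the restriction of a Borel map $\Psi$ to a set of full measure for the law of $Z$ is continuous, then $\Psi(Z)$ has order at most $k$.

(2) Every $(k,C)$-dominated $\nu$ satisfies $\E_\nu\|Z\|\leqslant C\,\E\|Z\|$, and the laws of $Z$ under all such $\nu$ form a tight family.

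(3) A sequence of $(k,C)$-dominated measures is a $k$-approximation if, in some coordinate system, its finite dimensional distributions converge to those of $\PP$. Along every $k$-approximation the law of $Z$ converges to its law under $\PP$.
\end{lem}

\begin{proof}
Write $Z=\sum_rZ_r$, where each $Z_r$ is a polynomial of degree at most $k$ in finitely many coordinates and $\sum_r2^r\E\|Z_r\|<\infty$. Let $(\ell_j)$ be a norming sequence in the unit ball of $E^*$. The variables $2^r\ell_j(Z_r)$ and $2^{-i}\xi_i$ form an enhancement. Under (\ref{convergence}) each $Z_r(w_n)$ converges, and the series is uniformly summable. This proves (1).

The inequality in (2) follows by monotone convergence. Hence $\sup_r2^r\|Z_r\|$ is bounded in $L^1(\nu)$, uniformly in $\nu$. Each $Z_r$ takes values in a finite dimensional space, so a bound on this supremum confines $Z$ to a compact set.

If the finite dimensional distributions converge, so does the law of $\sum_{r\leqslant n}Z_r$. By (2) the remainder is uniformly small, so the law of $Z$ converges. Taking $Z$ to be the identity gives weak convergence on $W$. Conversely, weak convergence gives convergence of finite dimensional distributions for a coordinate system chosen in $W^*$. This proves (3).
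\end{proof}

The key step is the next lemma, which produces polynomials from an invariance principle.

\begin{lem}\label{sandwich}
Let $G$ be a bounded real functional such that $\E_{\nu_m}G\to\E G$ along every $k$-approximation. For every $\varepsilon>0$ there are a continuous function $g$ of finitely many coordinates and an enhancement $\X$ of degree $k$ such that
\[
G\leqslant g+\|\X\|\ \text{ a.s.},\qquad\E|g-G|\leqslant\varepsilon,\qquad\E\|\X\|\leqslant2\varepsilon.
\]
\end{lem}

\begin{proof}
Choose a sequence of bounded continuous functions of finitely many coordinates, starting with the constant $1$, which determines convergence of finite dimensional distributions. Put $a=\E G+\varepsilon$. By the hypothesis and Lemma \ref{basic}(3), the span $\mathcal V$ of some finite initial segment has the following property:
\begin{equation}\label{primal}
\E_\nu G\leqslant a\quad\text{for every $(k,2)$-dominated $\nu$ which agrees with $\PP$ on $\mathcal V$.}
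\end{equation}
Indeed, counterexamples for longer and longer segments would form a $k$-approximation.

Let $\mathcal N$ be the set of finite maxima $\max_j|Q_j|$ with $Q_j\in\mathcal P_k$. It is a convex cone, because $\max_i|Q_i|+\max_j|R_j|=\max_{i,j,\pm}|Q_i\pm R_j|$. Consider the convex set
\[
\mathcal K=\{u\in L^2:\ u\leqslant g+N\text{ for some }g\in\mathcal V,\ N\in\mathcal N\text{ with }\E g+2\E N\leqslant a\}.
\]
We claim that $G$ belongs to its closure. Otherwise there is $\rho\in L^2$ with $\sup_{u\in\mathcal K}\E[\rho u]<\E[\rho G]$. Since $\mathcal K$ is stable under subtracting nonnegative functions, $\rho\geqslant0$, and we normalize $\E\rho=1$. For $t\geqslant0$, $g\in\mathcal V$ and $N\in\mathcal N$, the set $\mathcal K$ contains
\[
a\pm t(g-\E g)\qquad\text{and}\qquad a+t(N-2\E N).
\]
Letting $t\to\infty$ shows that $\nu=\rho\,\PP$ agrees with $\PP$ on $\mathcal V$ and is $(k,2)$-dominated. Taking $t=0$ gives $\E_\nu G>a$, contrary to (\ref{primal}).

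Thus $G\leqslant g_n+N_n+e_n$, where $g_n\in\mathcal V$, $N_n\in\mathcal N$, $\E g_n+2\E N_n\leqslant a$ and $e_n\to0$ in $L^2$. The nonnegative function $g_n+N_n+e_n-G$ has mean at most $\varepsilon-\E N_n+o(1)$. It follows that
\[
\E N_n\leqslant\varepsilon+o(1),\qquad\E|g_n-G|\leqslant\varepsilon+o(1).
\]
The space $\mathcal V$ is finite dimensional, and $(N_n)$ is bounded in $L^2$ by (\ref{moments}). Along a subsequence, therefore, $g_n\to g\in\mathcal V$ and $N_n\to N$ weakly in $L^2$. In the limit $G\leqslant g+N$, $\E N\leqslant\varepsilon$ and $\E|g-G|\leqslant\varepsilon$.

By Mazur's theorem there are $N_n'\in\mathcal N$ with $\sum_n\E|N_n'-N|\leqslant\varepsilon$. Let $\X$ list the polynomials occurring in all the $N_n'$. Then $\|\X\|=\sup_nN_n'\geqslant N$ almost surely, and $\E\|\X\|\leqslant2\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{characterization}]
\emph{Necessity.} Let $\X$ and $W_0$ be as in the definition. By Lusin's theorem we may take $W_0$ to be a countable union of compact sets on which $\X:W\to\R^{\mathbb N}$ and $F$ are continuous and $\|\X\|$ is finite. On $W_0$ the map $F$ is constant on the fibres of $\X$. So $F=\Psi(\X)$ there, with $\Psi$ Borel on the $\sigma$-compact set $\X(W_0)$.

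Along a $k$-approximation the law of $\X$ in $\R^{\mathbb N}$ converges by Lemma \ref{basic}(3), and the laws of $\|\X\|$ are tight. Every subsequence therefore has a further subsequence along which $(\X,\|\X\|)$ converges in law. By Skorokhod's representation we obtain copies $x_m$ of $\X$ under $\nu_m$ which almost surely are bounded in $\ell^\infty$ and converge coordinatewise to a copy $x$ of $\X$ under $\PP$. All of them lie in $\X(W_0)$, since $\nu_m\ll\PP$. Hence $\Psi(x_m)\to\Psi(x)$ almost surely.

\emph{Sufficiency.} Let $G_1,G_2,\dots$ list the functionals $\pm\min(1,\operatorname{dist}(F,s))$, with $s$ in a countable dense set. Apply Lemma \ref{sandwich} to $G_i$ with $\varepsilon=4^{-i-j}$, obtaining $g_{ij}$ and $\X_{ij}$. The sequences $2^{i+j}\X_{ij}$ and the variables $2^{-n}\xi_n$ together form an enhancement $\X$. On a set $W_0$ of full measure we have $G_i\leqslant g_{ij}+2^{-j}\|\X\|$ for all $i,j$, and $g_{ij}\to G_i$ as $j\to\infty$. If $w_n,w\in W_0$ satisfy (\ref{convergence}), then
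\[
\limsup_nG_i(w_n)\leqslant g_{ij}(w)+2^{-j}\sup_n\|\X(w_n)\|.
\]
The right side tends to $G_i(w)$ as $j\to\infty$. Since the list contains both signs, $G_i(w_n)\to G_i(w)$ for every $i$, and so $F(w_n)\to F(w)$.
\end{proof}

To apply the theorem we need dominated measures. The next result says that the noise may be resampled block by block, in an adapted way, provided the first $k$ moments of each block are kept. The constant does not depend on the number of blocks, so the resulting measures can be nearly singular to $\PP$. Extrapolation in a noise parameter, as in the proof, is a familiar device in the theory of decoupling (see \cite{Kwapien}).

\begin{prop}\label{resampling}
Split a coordinate system into finite or infinite blocks $x_0,\dots,x_n$, with Gaussian laws $\PP_0,\dots,\PP_n$. For $1\leqslant i\leqslant n$, let $\Xi_i(x_0,\dots,x_i)$ take values in $[-1,1]$ and satisfy
\[
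\int\Xi_i(x_0,\dots,x_i)\,Q(x_i)\,\PP_i(dx_i)=0
\]
for every polynomial $Q$ of degree at most $k$. Then $\nu=\prod_{i=1}^n(1+\Xi_i)\,\PP$ is $(k,C)$-dominated, with $C$ depending only on $k$.
\end{prop}

\begin{proof}
Let $X=(X_0,\dots,X_n)$ have law $\nu$. Thus $X_0$ has law $\PP_0$, and given $X_{<i}$ the block $X_i$ has law $(1+\Xi_i)\PP_i$. Fix $u\in[0,1/2]$ and put $Y_0=X_0$. Given $X$, choose $Y_1,\dots,Y_n$ independently as follows. With probability $u$ let $Y_i=X_i$, and otherwise sample $Y_i$ from the probability measure
\begin{equation}\label{complement}
\Big(1-\frac{u}{1-u}\,\Xi_i(X_{<i},\cdot)\Big)\PP_i.
\end{equation}
Given $(X_{<i},Y_{<i})$, the density of $Y_i$ with respect to $\PP_i$ is $u(1+\Xi_i)+(1-u)-u\Xi_i=1$. Hence $Y=Y^{(u)}$ has law $\PP$.

The measure (\ref{complement}) has Gaussian moments up to order $k$. For a monomial $Q=\prod_iQ_i(x_i)$ of degree at most $k$, it follows that
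\[
\E[Q(Y^{(u)})\mid X]=Q_0(X_0)\prod_{i\geqslant1}\big(uQ_i(X_i)+(1-u)\E Q_i\big).
\]
At most $k$ factors depend on $u$. The right side is thus a polynomial in $u$ of degree at most $k$, and its value at $u=1$ is $Q(X)$. Lagrange interpolation at the points $u_r=r/(2k)$ gives constants $c_r$, depending only on $k$, with
\[
Q(X)=\sum_{r=0}^kc_r\,\E[Q(Y^{(u_r)})\mid X].
\]
By linearity this holds for all polynomials of degree at most $k$. Jensen's inequality gives domination with $C=\sum_r|c_r|$. It extends to $\mathcal P_k$ because $\nu$ has a bounded density.
\end{proof}

We shall mostly use one form of $\Xi_i$. Given $k$, fix a nonzero even function $q$ with $|q|\leqslant1$ which is orthogonal, for the standard Gaussian measure, to the polynomials of degree at most $k$. For a standard Gaussian variable $\xi$ put $\hat q(a)=\E[q(\xi)e^{ia\xi}]$. This function is real, even, analytic and not identically zero, so
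\begin{equation}\label{qhat}
\hat q(0)=0,\qquad\hat q(a)\sim c\,a^{n_0}\quad(a\to0)
\end{equation}
for some $c\neq0$ and $n_0\geqslant1$. On a block $(\eta_i,\zeta_i)$ of two coordinates we take
\begin{equation}\label{tilt}
\Xi_i=\theta_i\,q(\eta_i)\sgn\zeta_i,
\end{equation}
where $\theta_i\in[-1,1]$ depends on earlier blocks, but not on $\zeta_1,\dots,\zeta_n$. Under $\nu$ the coordinates other than the $\zeta_i$ keep their joint law. Given these coordinates, the $\zeta_i$ are independent, with second moment $1$ and mean $\kappa\theta_iq(\eta_i)$, where $\kappa=\sqrt{2/\pi}$.

\section{Converse Theorems for Brownian Motion}

In this section $B$ is a Brownian motion in $\R^d$ on $[0,1]$. Let $\mathcal D_l$ be the set of dyadic intervals of length $\delta=2^{-l}$, and let $\mathcal G_l$ be generated by the values of $B$ at their endpoints. For $I\in\mathcal D_l$ with left and right halves $I',I''$, put $h_I=\delta^{-1/2}(1_{I'}-1_{I''})$. The components of $B_1$ and of the integrals $\int h_I\,dB$ form a coordinate system.

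\begin{defn}
An \emph{additive functional} is a family of random variables $A_I$, indexed by the dyadic intervals, such that $A_I$ is a function of $(B_t)_{t\in I}$, $A_I=A_{I'}+A_{I''}$, and $\sup_l\sum_{I\in\mathcal D_l}\E A_I^2<\infty$. A \emph{germ of degree $k$} on $I=[s,t]$ is a finite sum $\sum_ig_i(B_s,B_t)Q_i$, where the $g_i$ are bounded Borel functions and the $Q_i$ are polynomials of degree at most $k$ in finitely many increments of $B$ inside $I$.
\end{defn}

The sewing lemma builds a pathwise integral from germs whose errors are summable in absolute value. Our first result goes in the opposite direction.

\begin{thm}\label{converse sewing}
Let $A$ be an additive functional such that $A_{[0,1]}$ has order at most $k$. Then there are germs $G_I$ of degree $k$ such that
\[
\sum_{I\in\mathcal D_l}|A_I-G_I|\to0\quad\text{in probability as }l\to\infty.
\]
\end{thm}

\begin{proof}
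Let $\rho_I$ be the $L^1$ distance from $A_I$ to the germs of degree $k$. By the Hahn--Banach theorem there is a function $\Xi_I$ of $(B_t)_{t\in I}$ with $|\Xi_I|\leqslant1$ which annihilates these germs and satisfies $\E[\Xi_IA_I]=\rho_I$. Germs may be multiplied by bounded functions of $(B_s,B_t)$. By the Markov property, therefore, $\E[\Xi_IG\mid\mathcal G_l]=0$ for every germ $G$ on $I\in\mathcal D_l$. Put $b_I=\E[\Xi_IA_I\mid\mathcal G_l]$. Then
\begin{equation}\label{dual}
|b_I|\leqslant\E\big[|A_I-G|\bigm|\mathcal G_l\big]
\end{equation}
for every germ $G$. In particular $\E|b_I|\leqslant\rho_I=\E b_I$, so $b_I\geqslant0$.

Let $S_l=\sum_{I\in\mathcal D_l}b_I$, $\theta=1/\max(1,S_l)$ and $\nu_l=\prod_{I\in\mathcal D_l}(1+\theta\Xi_I)\,\PP$. Proposition \ref{resampling} applies, with $x_0$ generating $\mathcal G_l$ and one further block for the bridge over each $I$. As $\nu_l=\PP$ on $\mathcal G_l$, these measures form a $k$-approximation.

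Under $\nu_l$ and given $\mathcal G_l$, the $A_I$ are independent, with means $\E[A_I\mid\mathcal G_l]+\theta b_I$ and variances at most $2\E[A_I^2\mid\mathcal G_l]$. Thus $A_{[0,1]}$ is bounded in $L^2(\nu_l)$ and
\[
\E_{\nu_l}A_{[0,1]}=\E A_{[0,1]}+\E\min(1,S_l).
\]
By Theorem \ref{characterization}, $S_l\to0$ in probability. Choose $G_I$ with $\E|A_I-G_I|\leqslant\rho_I+4^{-l}$. By (\ref{dual}), the variable $\E[\sum_I|A_I-G_I|\mid\mathcal G_l]-S_l$ is nonnegative, and its mean is at most $2^{-l}$. So the conditional expectation tends to zero in probability, and so does the sum.
\end{proof}

\begin{cor}
For $d=1$, the local time $L_1$ at zero and the integral $\int_0^1\sgn(B)\,dB$ have infinite order.
\end{cor}

\begin{proof}
By Tanaka's formula it is enough to treat $L_1$. Suppose it has order at most $k$, and apply the preceding proof to the increments of $L$. Since $S_l\leqslant\E[L_1\mid\mathcal G_l]$, the $S_l$ are uniformly integrable, and $\sum_{I\in\mathcal D_l}\rho_I=\E S_l\to0$.

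Let $\rho^*$ be the $L^1$ distance from $L_1$ to the germs on $[0,1]$, for a Brownian motion started uniformly in $[0,1]$. For $\delta\leqslant s\leqslant1$ the density of $B_s/\sqrt\delta$ is at least $c\sqrt\delta$ on $[0,1]$. Scaling therefore gives $\rho_I\geqslant c\delta\rho^*$ for all but the first interval of $\mathcal D_l$. Hence $\rho^*=0$.

It follows that, for almost every $(x,y)\in(0,1)^2$, the local time at zero of the bridge from $x$ to $y$ belongs to $\mathcal P_k$. It vanishes with probability $1-e^{-2xy}\in(0,1)$. This is impossible, because a nonconstant element of $\mathcal P_k$ has an absolutely continuous law \cite{Shigekawa}.
\end{proof}

From now on $d=2$, the function $f:\R\to\R$ is bounded and $\alpha$-H\"older for some $\alpha\in(0,1]$, and
\[
F=\int_0^1f(B^1_t)\,dB^2_t.
\]
Let $\Delta_j$, $j\geqslant0$, be the Littlewood--Paley operators, with $\Delta_0$ the low frequency part. For a bounded open interval $J$ put
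\[
[f]_J=\sum_j2^j\|\Delta_jf\|_{L^1(J)}.
\]
Finiteness of all these sums means that $f$ lies locally in $B^1_{1,1}$. We can now state the main result of this section.

\begin{thm}\label{converse regularity}
(1) If $\sum_j2^j\|\Delta_jf\|_\infty<\infty$, then $F$ has order at most $2$.

(2) If $F$ has finite order, then $[f]_J<\infty$ for every $J$.

(3) If $[f]_J=\infty$ for every $J$, then every polynomial lift $Z$ satisfies
\begin{equation}\label{product}
\supp(Z,F)=\supp Z\times\R.
\end{equation}
\end{thm}

Part (1) is a sewing estimate of a known type (compare \cite{FS}), included to show that (2) has the right number of derivatives. For (2) and (3), the idea is to bias the signs of the coordinates of $B^2$, on many scales at once, by a rule that polynomials of degree $k$ cannot detect.

Fix $k$ and the corresponding $q$. Put $\eta_I=\int h_I\,dB^1$, $\zeta_I=\int h_I\,dB^2$ and $a_I=\int f(B^1_t)h_I(t)\,dt$. Then
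\begin{equation}\label{expansion}
F=B^2_1\int_0^1f(B^1_t)\,dt+\sum_{l\geqslant0}\sum_{I\in\mathcal D_l}a_I\zeta_I,\qquad\sum_{I\in\mathcal D_l}\E a_I^2\leqslant C2^{-l\alpha},
\end{equation}
because $|a_I|\leqslant C\delta^{1/2}(\operatorname{osc}_IB^1)^\alpha$. Let $\mathcal G^1_l$ be defined like $\mathcal G_l$, using $B^1$ alone. For $I\in\mathcal D_l$ we now set
\[
b_I=\E[q(\eta_I)a_I\mid\mathcal G^1_l],\qquad S_l=\sum_{I\in\mathcal D_l}|b_I|,\qquad D=\Big\{\sum_lS_l=\infty\Big\}.
\]

\begin{lem}\label{shift}
For every $a\in\R$ there is a $k$-approximation along which, for all $Z\in\mathcal P_k(E)$, the law of $(Z,F)$ converges to the law of $(Z,F+a1_D)$ under $\PP$.
\end{lem}

\begin{proof}
Given $m$, put $v_{m-1}=0$ and $v_l=\min(|a|/\kappa,\,S_m+\dots+S_l)$. Choose $m'\geqslant m$ so large that $\kappa v_{m'}\to|a|1_D$ in probability as $m\to\infty$. For $I\in\mathcal D_l$ with $m\leqslant l\leqslant m'$, let
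\[
\theta_I=\sgn(ab_I)\,\frac{v_l-v_{l-1}}{S_l}\qquad(0/0=0),
\]
and let $\theta_I=0$ on the other levels. Then $\theta_I$ is $\mathcal G^1_l$-measurable, $|\theta_I|\leqslant1$, and $\sum_I\theta_Ib_I=\sgn(a)v_{m'}$. Define $\nu_m$ by (\ref{tilt}), with the blocks $(\eta_I,\zeta_I)$ ordered by level. These measures form a $k$-approximation.

Let $F_m$ be the part of (\ref{expansion}) without the levels $l\geqslant m$. Then
\begin{align*}
F-F_m-\kappa\sum_I\theta_Ib_I={}&\sum_{l\geqslant m}\sum_{I\in\mathcal D_l}a_I\big(\zeta_I-\kappa\theta_Iq(\eta_I)\big)\\
&+\kappa\sum_{l\geqslant m}\sum_{I\in\mathcal D_l}\theta_I\big(q(\eta_I)a_I-b_I\big).
\end{align*}
Under $\nu_m$ the process $B^1$ is still a Brownian motion. On a fixed level, the terms in the first line are independent and centred given $B^1$. Those in the second line are independent and centred given $\mathcal G^1_l$. By (\ref{expansion}), the whole expression has norm at most $C2^{-m\alpha/2}$ in $L^2(\nu_m)$.

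If $Z$ depends on finitely many coordinates and $m$ is large, then $(Z,F_m,v_{m'})$ has the same law under $\nu_m$ and $\PP$. This proves the assertion for such $Z$. The general case follows from Lemma \ref{basic}(2).
\end{proof}

\begin{lem}\label{divergence}
If $[f]_J=\infty$ for some $J$, then $\PP(D)>0$. If this holds for every $J$, then $\PP(D)=1$.
\end{lem}

\begin{proof}
For $I=[s,t]\in\mathcal D_l$ we have $b_I=\beta_l(B^1_s,B^1_t-B^1_s)$, with a function $\beta_l$ which does not depend on $I$. Let $p_\delta$ be the centred Gaussian density of variance $\delta$, and put
\[
\Gamma_l(J)=\delta^{-1}\int_J\int_\R|\beta_l(x,y)|\,p_\delta(y)\,dy\,dx.
\]
We first show that
\begin{equation}\label{besov}
\sum_l\Gamma_l(J)<\infty\quad\Longrightarrow\quad[f]_{J'}<\infty\ \text{ whenever }\overline{J'}\subset J.
\end{equation}
By scaling,
\[
\int\beta_l(x,y)p_\delta(y)\,dy=\sqrt\delta\int f(x+\sqrt\delta z)\,\Lambda(dz),
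\]
where the finite signed measure $\Lambda$ is defined by
\[
\int g\,d\Lambda=\E\Big[q(\eta_{[0,1]})\int_0^1g(B^1_u)h_{[0,1]}(u)\,du\Big].
\]
Since $B^1_u-\min(u,1-u)\eta_{[0,1]}$ is independent of $\eta_{[0,1]}$, its Fourier transform is
\[
\hat\Lambda(\omega)=\int_0^{1/2}\hat q(\omega u)\,e^{\omega^2u^2/2}\big(e^{-\omega^2u/2}-e^{-\omega^2(1-u)/2}\big)\,du.
\]
This function is smooth and even. By (\ref{qhat}) it does not vanish for small $\omega\neq0$. Fix a large integer $j_0$ and put $g_j(x)=\int f(x+2^{-j-j_0}z)\Lambda(dz)$. Dividing the multiplier of $\Delta_j$ by $\hat\Lambda(2^{-j-j_0}\,\cdot)$, we find a Schwartz function $\chi$ with $\Delta_jf=2^j\chi(2^j\cdot)*g_j$ for all $j\geqslant1$. The $g_j$ are uniformly bounded, so
\[
2^j\|\Delta_jf\|_{L^1(J')}\leqslant C2^j\|g_j\|_{L^1(J)}+C2^{-j}\leqslant C\,\Gamma_{2j+2j_0}(J)+C2^{-j}.
\]
This proves (\ref{besov}).

Now let $K$ be a dyadic interval of length $\tau$. Condition on $B^1$ up to the left endpoint of $K$, where it has the value $x_0$, and let $J=(x_0-R\sqrt\tau,x_0+R\sqrt\tau)$. For $\delta\leqslant\tau/2$, let $U_l$ be the sum of $|b_I|1_J(B^1_s)$ over the intervals $I=[s,t]\in\mathcal D_l$ in the right half of $K$. For these $s$, the density of $B^1_s$ on $J$ lies between $c_R\tau^{-1/2}$ and $\tau^{-1/2}$. Hence
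\[
\E U_l\geqslant\tfrac12c_R\sqrt\tau\,\Gamma_l(J).
\]
By the Markov property, two intervals separated by a gap $i\delta>0$ contribute at most $\tau^{-1/2}(i\delta)^{-1/2}\delta^2\Gamma_l(J)^2$ to $\E U_l^2$. Equal and adjacent intervals contribute at most $C_f\delta^\alpha$ in total, by the bound on $a_I$. Therefore
\[
\|U_l\|_{L^2}\leqslant C\sqrt\tau\,\Gamma_l(J)+C_f2^{-l\alpha/2},
\]
where $C$ is absolute. If $\sum_l\Gamma_l(J)=\infty$, the Paley--Zygmund inequality for the partial sums shows that $\sum_lU_l=\infty$ with conditional probability at least some $c_R'>0$ depending only on $R$.

For the first assertion, take $K=[0,1]$ and $R$ large, and use (\ref{besov}). For the second, take $R=1$ and apply the bound successively to the $1/\tau$ dyadic intervals of length $\tau$. We obtain $\PP(D^c)\leqslant(1-c_1')^{1/\tau}$, and $\tau$ is arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{converse regularity}]
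If $F$ has order at most $k$, then $F$ and $F+1_D$ have the same law, by Theorem \ref{characterization} and Lemma \ref{shift}. Comparing means gives $\PP(D)=0$, and (2) follows from Lemma \ref{divergence}.

In case (3), take $k$ at least the degree of $Z$. Then $\PP(D)=1$. The closed set $\supp(Z,F)$ has full measure under every $\nu\ll\PP$, so by Lemma \ref{shift} it contains $\supp(Z,F+a)$ for all $a$. It is thus invariant under translations of the second variable, which is (\ref{product}).

It remains to prove (1). For $I=[s,t]\in\mathcal D_l$ let $B_I=B_t-B_s$ and $\mathbb B_I=\int_I(B^1_u-B^1_s)\,dB^2_u$, and put
\[
R_l=\Big(2^{-l}\sum_{I\in\mathcal D_l}\big|(2^{l/2}B_I,2^l\mathbb B_I)\big|^3\Big)^{1/3},\qquad R=\sup_lR_l.
\]
The variables $R_l^3$ have a common mean and variance $C2^{-l}$, so $R$ is integrable. Each $R_l$ is a norm of a vector with entries in $\mathcal P_2$, and $|B_I|,|\mathbb B_I|\leqslant R$. Hence there is an enhancement of degree $2$ with $\|\X\|=R$ which contains the components of all the $B_I$ and $\mathbb B_I$.

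For $g\in C^2$, the sums
\[
T_l(g)=\sum_{I=[s,t]\in\mathcal D_l}\big(g(B^1_s)B^2_I+g'(B^1_s)\mathbb B_I\big)
\]
converge in $L^2$ to $\int g(B^1)\,dB^2$. Taylor's formula and the identity $\mathbb B_I=\mathbb B_{I'}+\mathbb B_{I''}+B^1_{I'}B^2_{I''}$ give
\begin{align*}
|T_l(g)|&\leqslant\big(2^{l/2}\|g\|_\infty+\|g'\|_\infty\big)R,\\
|T_{l+1}(g)-T_l(g)|&\leqslant C2^{-l/2}\|g''\|_\infty(1+R)^3.
\end{align*}
By Bernstein's inequality, the double series
\[
F=\sum_j\Big(T_{2j}(\Delta_jf)+\sum_{l\geqslant2j}(T_{l+1}-T_l)(\Delta_jf)\Big)
\]
converges absolutely and uniformly on every set where $R$ is bounded. Each term is continuous under (\ref{convergence}), so this version of $F$ is too.
\end{proof}

\begin{cor}\label{generic}
(1) Let $f(x)=\sum_jc_j2^{-j}\cos(2^jx)$ with $(c_j)$ bounded. Then $F$ has order at most $2$ if $\sum_j|c_j|<\infty$, and infinite order otherwise.

(2) For all $f$ in a residual subset of $C^1(\R/2\pi\mathbb Z)$, the functional $F$ has infinite order and (\ref{product}) holds for every polynomial lift.
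\end{cor}

\begin{proof}
The Fourier coefficients of a $2\pi$-periodic function satisfy
\begin{equation}\label{lacunary}
\sum_j2^j|\hat f(2^j)|\leqslant C[f]_{(0,2\pi)}.
\end{equation}
Together with Theorem \ref{converse regularity} this gives (1).

For (2), suppose that $[\,\cdot\,]_J$ is finite on a nonmeagre subset of $C^1(\R/2\pi\mathbb Z)$. By the Banach--Steinhaus theorem it is a bounded seminorm, and by translation so is $[\,\cdot\,]_{(0,2\pi)}$. Consider the classical Riesz products
\[
f_n'(x)=\operatorname{Im}\prod_{j=1}^n\big(1+in^{-1/2}\cos(4^jx)\big),\qquad f_n(0)=0.
\]
They have mean zero and $|f_n'|\leqslant\sqrt e$, while the left side of (\ref{lacunary}) is at least $\sqrt n/2$. This is a contradiction. It remains to let $J$ run through the intervals with rational endpoints.
\end{proof}

\begin{rem}
Take $f>0$ in the residual set. Then $dX=dB^1$, $dY=f(X)\,dB^2$ is a uniformly elliptic equation with $C^1$ coefficients. Its solution at time one is unbounded on every nonempty open subset of the support of every polynomial lift. The same holds for a sequence of lifts of unbounded degree with the product topology, such as the whole signature, because a basic open set involves finitely many of them. We do not determine which functions between $B^1_{\infty,1}$ and $B^1_{1,1,\mathrm{loc}}$ give finite order.
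\end{rem}

\section{Sharpness of the Universal Limit Theorem}

In this section $B=(B^1,B^2)$ is a fractional Brownian motion with independent components and Hurst parameter $H\in(1/4,1)$. We consider the equation
\begin{equation}\label{RDE}
dY_t=V(t,B^1_t,Y_t)\,dB^2_t,\qquad Y_0=y\in\R,
\end{equation}
which is an autonomous system for $(t,B^1,Y)$. If $V\in C^\gamma$ with $\gamma>1/H$, Theorem \ref{ULT} makes $Y_1$ a continuous function of $y$ and the canonical lift. The following result shows that no other polynomial lift does better, even if it is chosen after $V$.

\begin{thm}\label{sharpness}
Let $1<\gamma<1/H$. There are smooth functions $V_n$ with bounded derivatives, converging in $C^\gamma$ to a function $V$, with the following properties.

(1) The time-one maps of (\ref{RDE}) for $V_n$ almost surely converge uniformly to a bi-Lipschitz homeomorphism $\Phi$. There is no polynomial lift $Z$ and continuous map $\Psi$ on $\supp Z\times\R$ such that $\Phi(y)=\Psi(Z,y)$ almost surely for each $y$.

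(2) Let $g(t,x)=\partial_yV(t,x,0)$, so that $g\in C^{\gamma-1}$. The integral $M=\int_0^1g(t,B^1_t)\,dB^2_t$ exists as the $L^2$ limit of the corresponding integrals for $V_n$, and has infinite order. Moreover, $\PP(Z\in U,\,M>R)>0$ for every polynomial lift $Z$, every open set $U$ meeting $\supp Z$, and every $R$.
\end{thm}

We first construct $V$. Choose $r\in(\gamma,1/H)$, with $r>2$ if $H<1/2$. Let $\beta\in C_c^\infty(1,2)$ take values in $[0,1]$ and equal $1$ on $[5/4,7/4]$. With $\lambda_j=2^{j^2}$, put
\[
V_n(t,x,y)=\sum_{j=1}^n\lambda_j^{-r}\beta(2^jt)\cos(\lambda_jx)\sin(\lambda_jy).
\]
The $j$-th term has $C^\gamma$ norm at most $C\lambda_j^{\gamma-r}$, so $V_n$ converges in $C^\gamma$. Let
\[
M_j=\lambda_j^{1-r}\int_0^1\beta(2^jt)\cos(\lambda_jB^1_t)\,dB^2_t.
\]
As the components are independent, this rough integral is the Wiener integral taken conditionally on $B^1$. Indeed, both are limits of the integrals in which only $B^2$ is smoothed (see \cite[Chapter 15]{FV}).

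For a deterministic $u$ with compact support in $(0,1)$, the variance of $\int u\,dB^2$ is at most $\|u\|_\infty^2$ when $H\geqslant1/2$. When $1/4<H<1/2$ it equals
\[
c_H\iint_{\R^2}|u(t)-u(s)|^2|t-s|^{2H-2}\,ds\,dt\leqslant C\|u\|_{C^{1/4}}^2.
\]
Our choice of $r$ therefore gives $\varepsilon>0$ with
\begin{equation}\label{small}
\|M_j\|_{L^2(\PP)}\leqslant C\lambda_j^{-\varepsilon}.
\end{equation}
Although the $M_j$ are very small under $\PP$, they can be made large under dominated measures.

\begin{lem}\label{large}
For every $k$ there are a constant $C$ and $(k,C)$-dominated measures $\nu_{m,n}$, $1\leqslant m\leqslant n$, such that
\[
\nu_{m,n}(M_j<2j+2)\leqslant C2^{-j},\qquad m\leqslant j\leqslant n.
\]
The family $(M_j)_{j\notin[m,n]}$ has the same law under $\nu_{m,n}$ and $\PP$, and so does the family $(B_t)_{t\notin[2^{-n},2^{1-m}]}$.
\end{lem}

\begin{proof}
We first construct suitable coordinates. Choose a power $\delta_j$ of $2$ with $4^{-j}/2<\lambda_j\delta_j^H\leqslant4^{-j}$. Let $\mathcal C_j$ be the set of the $2^{-j-1}/\delta_j$ dyadic intervals of length $\delta_j$ in $2^{-j}[5/4,7/4]$.

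Take $\chi_1,\chi_2\in C_c^\infty(0,1)$ as follows. The function $\chi_2$ increases from $0$ to $1$ on $[1/5,2/5]$, decreases to $0$ on $[3/5,4/5]$, and is locally constant elsewhere. The function $\chi_1$ equals $1$ on $[1/5,2/5]$ and vanishes on $[1/2,1]$. For $I\in\mathcal C_j$ with left endpoint $s$, put
\[
e^i_I(t)=\varepsilon_0\delta_j^H\chi_i\big((t-s)/\delta_j\big),\qquad i=1,2.
\]
We claim that, for small $\varepsilon_0>0$, each family satisfies
\begin{equation}\label{bessel}
\Big\|\sum_Ix_Ie^i_I\Big\|_{\mathcal H}^2\leqslant\sum_Ix_I^2
\end{equation}
in the Cameron--Martin space of one component. Write $\|u\|_{(a)}^2=\int|\omega|^{2a}|\hat u|^2d\omega$. The spectral representation of fractional Brownian motion gives $\|u\|_{\mathcal H}\leqslant C\|u\|_{(H+1/2)}$ for $u\in C_c^\infty(0,1)$. Let $u_j=\sum_{I\in\mathcal C_j}x_Ie^i_I$ and $z_j^2=\sum_{I\in\mathcal C_j}x_I^2$. Then
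\[
\|u_j\|_{(a)}\leqslant C\varepsilon_0\delta_j^{H+1/2-a}z_j
\]
for $a=0,2$ by disjointness of supports, and for $0\leqslant a\leqslant2$ by interpolation. For $j\leqslant j'$ it follows that
\[
|\langle u_j,u_{j'}\rangle_{(H+1/2)}|\leqslant\|u_j\|_{(H+1)}\|u_{j'}\|_{(H)}\leqslant C\varepsilon_0^2(\delta_{j'}/\delta_j)^{1/2}z_jz_{j'}.
\]
Since $\delta_{j+1}\leqslant\delta_j/2$, summation gives (\ref{bessel}).

By (\ref{bessel}), the Gaussian variables associated with the $e^i_I$ have covariance at most the identity. Enlarge the Wiener space and add to them independent Gaussian families with the complementary covariances. We obtain independent standard Gaussian variables $\eta_I,\zeta_I$ such that $(B^1,\eta)$ is independent of $(B^2,\zeta)$ and
\[
\E[\eta_IB^1_t]=e^1_I(t),\qquad\E[\zeta_IB^2_t]=e^2_I(t).
\]
It is enough to work on the enlarged space, because the marginal on $W$ of a dominated measure is dominated.

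We next choose the bias. The process $B'=B^1-\sum_I\eta_Ie^1_I$ is independent of $\eta$ and $\zeta$. For $I\in\mathcal C_j$ put
\[
a_I=\lambda_j^{1-r}\int_I\cos(\lambda_jB^1_t)\,de^2_I(t),\qquad b_I=\E[q(\eta_I)a_I\mid B'],\qquad S_j=\sum_{I\in\mathcal C_j}|b_I|.
\]
Define $\nu_{m,n}$ by (\ref{tilt}), with $\theta_I=\sgn b_I$ for $I\in\mathcal C_m\cup\dots\cup\mathcal C_n$. The variables $B_t$ with $t\notin[2^{-n},2^{1-m}]$ are orthogonal to these blocks and keep their law.

Given $(B^1,\eta)$, the covariance of $M_j$ and $\zeta_I$ is $a_I$ for $I\in\mathcal C_j$, and zero otherwise. So
\[
M_j=R_j+\sum_{I\in\mathcal C_j}a_I\zeta_I,\qquad\E R_j^2+\sum_{I\in\mathcal C_j}\E a_I^2=\E M_j^2,
\]
where $(B^1,\eta,(R_j)_j)$ is independent of $\zeta$ under $\PP$. In particular the $M_j$ with $j\notin[m,n]$ keep their joint law. For $j\in[m,n]$ we write
\[
M_j-\kappa S_j=R_j+\sum_{I\in\mathcal C_j}a_I\big(\zeta_I-\kappa\theta_Iq(\eta_I)\big)+\kappa\sum_{I\in\mathcal C_j}\theta_I\big(q(\eta_I)a_I-b_I\big).
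\]
Under $\nu_{m,n}$, the terms of the first sum are independent and centred given $(B^1,\eta)$. Those of the second are independent and centred given $B'$, because $a_I$ depends only on $B'$ and $\eta_I$. By (\ref{small}),
\begin{equation}\label{fluctuation}
\|M_j-\kappa S_j\|_{L^2(\nu_{m,n})}\leqslant3\|M_j\|_{L^2(\PP)}\leqslant C\lambda_j^{-\varepsilon}.
\end{equation}

It remains to bound $S_j$ from below; its law is the same under $\nu_{m,n}$ and $\PP$. Let $I^+=s+\delta_j[1/5,2/5]$. On $I^+$ we have $B^1=B'+\varepsilon_0\delta_j^H\eta_I$, while $B^1=B'$ where $e^2_I$ decreases. As $\hat q(0)=0$,
\[
b_I=\lambda_j^{1-r}\,\hat q(\varepsilon_0\lambda_j\delta_j^H)\,\varepsilon_0\delta_j^H\,c_I,
\]
where $c_I$ is the average of $\cos(\lambda_jB'_t)$ over $I^+$ with respect to the normalized measure $de^2_I$. Increments of $B'$ have no greater variance than those of $B^1$, so
\[
\E|c_I-\cos(\lambda_jB'_s)|\leqslant\lambda_j\delta_j^H\leqslant4^{-j}.
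\]
Every centred Gaussian variable $\xi$ satisfies $\PP(|\cos\xi|\leqslant a)\leqslant Ca$ with an absolute constant, since its density decreases away from zero. Hence $\PP(|c_I|<2^{-j})\leqslant C2^{-j}$. Outside an event of probability $C2^{-j}$, at least half of the intervals in $\mathcal C_j$ therefore have $|c_I|\geqslant2^{-j}$. In that case (\ref{qhat}) and the inequality $\delta_j^{H-1}\geqslant\lambda_j^{1/H-1}$ give, for large $j$,
\[
\kappa S_j\geqslant c\,4^{-(n_0+1)j}\lambda_j^{1/H-r}\geqslant2j+3.
\]
Together with (\ref{fluctuation}) this proves the lemma, after enlarging $C$ to cover small $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharpness}]
By (\ref{small}), $M=\sum_jM_j$ converges in $L^2$, and absolutely almost surely. For any $k$, the measures $\nu_{m,m}$ form a $k$-approximation. This follows from Lemma \ref{basic}(3), with coordinates obtained by orthonormalizing the values of $B$ at rational times. Under these measures $M-M_m$ is tight and $M_m\to\infty$ in probability. By Theorem \ref{characterization}, $M$ has infinite order. If $Z$ has degree at most $k$ and $U$ meets its support, then $\liminf_m\nu_{m,m}(Z\in U)>0$. So $\nu_{m,m}(Z\in U,\,M>R)>0$ for large $m$, and (2) follows from absolute continuity.

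For (1), let $(\psi_a)_{a\in\R}$ be the flow of $\dot z=\sin z$. It fixes $\pi\mathbb Z$, its derivative lies between $e^{-|a|}$ and $e^{|a|}$, and $\tan(\psi_a(z)/2)=e^a\tan(z/2)$ on $(0,\pi)$. The flow of (\ref{RDE}) over $[2^{-j},2^{1-j}]$ is
\[
\phi_j(y)=\lambda_j^{-1}\psi_{M_j}(\lambda_jy).
\]
This is clear for smooth drivers and passes to the limit by Theorem \ref{ULT}. The time-one map for $V_n$ is thus $\Phi_n=\phi_1\circ\dots\circ\phi_n$. With $\Sigma=\sum_j|M_j|$, we have $e^{-\Sigma}\leqslant\Phi_n'\leqslant e^\Sigma$ and $|\Phi_{n+1}-\Phi_n|\leqslant\pi e^\Sigma/\lambda_{n+1}$. So $\Phi_n$ converges uniformly to a bi-Lipschitz homeomorphism $\Phi$ with $\Phi(0)=0$.

Suppose that $\Phi(y)=\Psi(Z,y)$ with $Z\in\mathcal P_k(E)$ and $\Psi$ continuous. Fix $m$ so large that, for every $n\geqslant m$, the event
\[
\{M_j\geqslant2j+2\text{ for all }m\leqslant j\leqslant n\}
\]
has $\nu_{m,n}$-probability at least $1/2$. Since $\lambda_{j+1}=2^{2j+1}\lambda_j$, on this event
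\[
\phi_j\Big(\frac{\pi}{2\lambda_{j+1}}\Big)\geqslant\frac{\pi}{2\lambda_j},\qquad m\leqslant j\leqslant n.
\]
The point $y_n=\pi/\lambda_{n+1}$ is fixed by all $\phi_j$ with $j>n$. By monotonicity, on the same event,
\[
\Phi(y_n)\geqslant\frac{\pi}{2\lambda_m}\exp\Big(-\sum_{j<m}|M_j|\Big).
\]
The law of the right side under $\nu_{m,n}$ does not depend on $n$. Hence there is $c>0$ with $\nu_{m,n}(\Phi(y_n)\geqslant c)\geqslant1/4$ for all $n\geqslant m$.

On the other hand, by Lemma \ref{basic}(2) there is a compact set $K\subset\supp Z$ with $\nu_{m,n}(Z\in K)\geqslant7/8$ for all $n$. Since $\Psi$ is uniformly continuous on $K\times[0,1]$, the variables $\Phi(y_n)=\Psi(Z,y_n)-\Psi(Z,0)$ tend to zero uniformly on $\{Z\in K\}$, outside a null set. This contradiction completes the proof.
\end{proof}

\begin{rem}
The two parts describe different failures. Part (1) excludes continuity on the whole support, which is the property used to transfer large deviations by the contraction principle in \cite{LQZ} and \cite{BGQ}. Part (2) excludes continuity at even one point. The endpoint $\gamma=1/H$ is not treated here, except for Brownian integrals, where Corollary \ref{generic} settles it negatively.
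\end{rem}

\end{document}
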